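\documentclass[10pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.6cm]{geometry}
\usepackage[hidelinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\p}{\partial}
\newcommand{\e}{\epsilon}
\newcommand{\ls}{\lesssim}
\newcommand{\U}{\langle U\rangle}
\newcommand{\M}{\mathcal M}
\newcommand{\G}{\mathcal G}
\newcommand{\A}{\mathcal A}
\newcommand{\X}{\mathcal X}
\newcommand{\Ric}{\mathrm{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\supp}{\operatorname{supp}}

\begin{document}

\title{Formation of a common trapped surface in the high-energy collision of two Kerr black holes}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We show that two black holes of comparable mass can merge, in the sense that a trapped surface forms around both. For any two subextremal Kerr black holes we construct smooth asymptotically flat vacuum data in which they approach each other from far apart, at a large but finite Lorentz factor. The holes carry all but a vanishing fraction of the ADM energy, and no outer trapped surface encloses both of them initially. The development contains a smooth trapped sphere that does. This holds for impact parameters up to $3.2$ times the energy of each hole, and confirms for actual black holes a prediction of Penrose and Eardley--Giddings based on distributional shock waves. The proof estimates the field of a boosted black hole, whose decay matches the signature for decay rates of An and An--Athanasiou, and renormalizes the two components that the boost amplifies.
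\end{abstract}

\section{Introduction}

\subsection{Background}
This paper concerns the two-body problem for the Einstein vacuum equations
\begin{equation}
\Ric(g)=0
\end{equation}
in $3+1$ dimensions. A closed spacelike surface is \emph{trapped} if both of its future null expansions $\theta_\pm$ are negative, and \emph{weakly outer trapped} if the outgoing one satisfies $\theta_+\le0$. Such surfaces are the quasi-local signs of a black hole \cite{P65,AM}. Accordingly, two black holes are said to merge when a connected surface of this kind appears around both. Mergers have been simulated numerically since \cite{Pr}. To our knowledge, however, it has not been proved that two well separated black holes of comparable mass, which carry essentially all the energy of a vacuum spacetime, can merge.

\subsubsection{The case of incoming radiation}
Christodoulou \cite{Chr} proved that a short pulse of gravitational waves can form a trapped surface. Klainerman and Rodnianski \cite{KR} organized his estimates by a signature, and An and Luk \cite{AL} reached the scale-critical regime. An \cite{An12,An} introduced the \emph{signature for decay rates} $s_2$. With a large parameter $a$, a quantity $\phi$ is expected to have size $a^{s_2(\phi)}|u|^{-2s_2(\phi)-1}$, and the equations respect this count. An and Athanasiou \cite{AA} carried the method over to the Einstein--Maxwell system, where it has to be combined with a renormalization. For the relation of short pulses to boosts, see Carruth \cite{Ca}. In all these results the energy is supplied by radiation.

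\subsubsection{The case of several black holes}
Initial data with several black holes are well understood \cite{CM,CCI}. Shen and Wan \cite{SW} construct data that form several black holes with prescribed ADM parameters, and propose criteria for escape and for merger. Much less is known about the evolution. Andersson, Mars, Metzger and Simon \cite{AMMS} show that \emph{if} two apparent horizons come close enough, then a common one surrounds them. Hintz \cite{Hi} constructs mergers of a very light black hole with one of unit mass, including the relaxation to a final Kerr state. His construction is perturbative in the mass ratio.

\subsubsection{The ultrarelativistic case}
If a black hole is boosted to the speed of light while its energy $\mathcal E$ is kept fixed, its field degenerates to the Aichelburg--Sexl shock wave \cite{AS}. In the head-on collision of two such shocks, Penrose \cite{P74} found a marginally trapped surface made of two discs, of total area $32\pi\mathcal E^2$. Eardley and Giddings \cite{EG} extended this to impact parameters up to about $3.219\,\mathcal E$; see also \cite{KV}. These metrics have distributional curvature and point sources. That they describe the collision of real black holes is supported by formal expansions \cite{DE} and by numerics \cite{Sp}.

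The closest rigorous result is due to Li \cite{Li}. He replaces the particles by two short pulse beams of gravitational radiation, posed on null hypersurfaces, and obtains a piecewise smooth outer trapped surface in a smooth vacuum spacetime. His data contain no black holes.

\subsection{Main Results}
We first use units in which each hole has energy close to $1$. Fix two points $x_1,x_2\in\R^2$, a mass ratio $m_1/m_2$, and spin vectors $\vec a_i/m_i$ of length less than $1$. Put
\[
\lambda_i=\frac2{m_i},\qquad \gamma_i=\frac{\lambda_i+\lambda_i^{-1}}2,\qquad \lambda=\lambda_1,
\]
so that $\gamma_im_i=1+\lambda_i^{-2}$. The large parameter is $\lambda$. Let $g_1$ and $g_2$ be the Kerr metrics with parameters $(m_i,\vec a_i)$, moving with Lorentz factors $\gamma_i$ in opposite directions along the lines $x=x_i$ (see Section \ref{s:kerr}). Our first theorem provides the initial data.

\begin{theorem}\label{t1}
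There is a universal $\kappa>0$ with the following property. Let $\e\in(0,1)$, let $\lambda$ be sufficiently large, and put $R=\lambda^\kappa$. The construction of Sections \ref{s:st} and \ref{s:id}, with parameter $\e$, gives smooth asymptotically flat vacuum data on $\Sigma=\R^3\setminus(B_1\cup B_2)$, where $B_1,B_2$ are disjoint closed topological balls, such that:
\begin{itemize}
\item[(i)] On a neighbourhood of $\p B_i$ the data are induced by $g_i$ on a spacelike hypersurface crossing its event horizon. The two horizon sections are at distance at least $R/2$.
\item[(ii)] $E_{ADM}=\gamma_1m_1+\gamma_2m_2+O(R^{-1/2})$.
\item[(iii)] No connected weakly outer trapped surface in $\Sigma$ encloses both $B_1$ and $B_2$.
\end{itemize}
\end{theorem}

Let $D\subset\R^2$ be a smoothly bounded topological disc containing $x_1$ and $x_2$. Let $G_i$ solve $\Delta G_i=-16\pi\delta_{x_i}$ in $D$ with $G_i=0$ on $\p D$. We call $D$ \emph{admissible} if
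\begin{equation}\label{adm}
|\nabla G_1|\,|\nabla G_2|>4\quad\text{on }\p D .
\end{equation}
This is the strict form of the matching condition of \cite{EG}. An acausal sphere in the development projects, along any timelike vector field, to an embedded sphere in $\Sigma$. We say that it \emph{encloses both holes} if this projection encloses $B_1$ and $B_2$. The second theorem is the merger.

\begin{theorem}\label{t2}
Suppose that $D$ is admissible. If $\e$ is sufficiently small and then $\lambda$ is sufficiently large, the maximal future development of the data of Theorem \ref{t1} contains a smooth acausal trapped sphere that encloses both holes. Its area is $2|D|+O(\e)$.
\end{theorem}

A rescaling gives the statement for fixed black holes and large energy.

\begin{theorem}\label{t3}
Fix any two subextremal Kerr black holes and a number $0\le b\le3.2$. For all sufficiently large $\mathcal E$ there are smooth asymptotically flat vacuum data in which these holes approach each other with energies $(1+o(1))\mathcal E$ and impact parameter $b\,\mathcal E$, and for which the following hold.
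\begin{itemize}
\item The ADM energy is $(2+o(1))\mathcal E$, and the distance between the holes divided by $\mathcal E$ tends to infinity.
\item No connected weakly outer trapped surface encloses both holes initially.
\item The development contains a smooth acausal trapped sphere enclosing both holes.
\end{itemize}
If $b=0$, the area of this sphere divided by $\mathcal E^2$ can be made arbitrarily close to Penrose's value $32\pi$.
\end{theorem}

\begin{remark}
We do not control the evolution after the trapped surface has formed. In particular we prove nothing about the event horizon of the remnant or its final state. Collisions at moderate speed are not covered.
\end{remark}

\subsection{New Ingredients}
\begin{enumerate}
\item We estimate the Kerr field component by component. Ahead of a boosted hole, in ingoing Kerr--Schild coordinates, the field obeys the hierarchy of \cite{An,AA} with $a=\lambda^2$. Its largest component has size $\lambda$ in a layer of width $\lambda^{-1}$, but at unit distance ahead all components are $O(\lambda^{-4})$.

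\item Only two components are amplified by the boost. We remove both exactly, by flowing along null geodesics. A different renormalization appears in \cite{AA}. In the new coordinates the shock has bounded connection coefficients.

\item We glue the holes together just \emph{before the collision} and solve \emph{backwards}. The error then stays in the gap between the shocks, so the metric near each hole remains exactly Kerr and no black hole stability theory is needed. The constraints are solved with the conic operators of Mao and Tao \cite{MT}.

\item We fill in each hole by a smooth metric with wider light cones. Time functions and optical functions of the filled metric then control causality in the true one, also in the strong field region.

\item The shape of our surface is Penrose's, and we view its halves as graphs as in \cite{KLR,EG,Li}. We bend the halves so that \emph{both} expansions become negative. Condition \eqref{adm} says that the corner between them contributes a timelike mean curvature vector, and we round it off in the spirit of \cite{KH,AM}.
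\end{enumerate}

\section{Setting, equations and notations}

\subsection{The boosted Kerr metrics}\label{s:kerr}
The laboratory coordinates are $(t,y)$, with $y=(x,z)\in\R^2\times\R$. We put $u=t-z$ and $v=t+z$, so that the Minkowski metric is $\eta=-du\,dv+|dx|^2$, with $\eta_{uv}=-\frac12$. Indices $A,B$ refer to $x$, and $\Delta$ is the Laplacian in $x$. The rest coordinates of the first hole are
\[
U=\lambda_1u,\quad V=v/\lambda_1,\quad X=x-x_1,\quad T=\tfrac12(U+V),\quad Z=\tfrac12(V-U),\quad r=(|X|^2+Z^2)^{1/2}.
\]
We write $Y=(V,X)$, $\U=(1+U^2)^{1/2}$ and $U_+=\max(U,0)$. For the second hole we exchange $u$ and $v$ and use $\lambda_2,x_2$. Every statement about the first hole has a mirror image, and we often drop the index.

In ingoing Kerr--Schild form,
\[
g_1=\eta+h_1,\qquad h_1=2H\,\ell\otimes\ell .
\]
Here $H\ge0$, the form $\ell$ is $\eta$-null with $\ell(\p_T)=1$, and both are independent of $T$. For $r>2m$, the function $H/m$ and the rest components of $\ell$ are smooth in $(X,Z,\vec a)$ and jointly homogeneous of degrees $-1$ and $0$. At $\vec a=0$ they equal $1/r$ and $dT+dr$.

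We remove the region where the Boyer--Lindquist radius is at most $m$. Its boundary lies between the inner and the outer horizon, so past-directed causal curves move away from it.

\subsection{Filling in the holes}
Fix a smooth $\chi_0:\R\to[0,1]$ that vanishes on $(-\infty,\frac12]$ and equals $1$ on $[1,\infty)$. For a radius $r_0\gg m$ define, on all of $\R^4$,
\[
\hat g=\eta+\hat h,\qquad \hat h=\chi_0(r/r_0)\,h_1,\qquad \mathfrak h=\chi_0(r/r_0)\,\frac2r\,(dT+dr)^2 .
\]
Since $H\ge0$, we have $g_1\ge\hat g\ge\eta$ as quadratic forms. Thus
\begin{equation}\label{cones}
g_1\text{-causal}\ \Longrightarrow\ \hat g\text{-causal}\ \Longrightarrow\ \eta\text{-causal}.
\end{equation}
In particular $t,u,v$ are nondecreasing along future causal curves of $g_1$, and $\hat g$-spacelike hypersurfaces are $g_1$-spacelike.

\subsection{Definition of signatures}
Let $\phi$ be a component of a covariant tensor, or a coordinate derivative of one. Suppose that it has $N_u$ lower indices $u$, $N_v$ lower indices $v$, and $N_A$ transverse indices. We define its signature and its weight by
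\[
s_2(\phi)=N_u+\tfrac12N_A,\qquad \omega(\phi)=N_u-N_v=2s_2(\phi)-(N_u+N_v+N_A).
\]
Up to an additive constant, $s_2$ is the signature of \cite{An,AA}, with $\p_u$ in the role of $e_3$. Both quantities are additive under products. Laboratory and rest components are related by
\begin{equation}\label{boost}
\phi^{\rm lab}=\lambda^{\omega(\phi)}\phi^{\rm rest}.
\end{equation}

\subsection{Conventions}
All asymptotic notation refers to $\lambda\to\infty$, and $R=\lambda^\kappa$. A quantity is \emph{negligible} if its laboratory $C^n$ norm is $O(R^c\lambda^{-4})$. Here $n\ge3$ and $c$ are universal, while the implied constant may depend on $\e$. In the course of the proof $n$ decreases and $c$ increases a fixed number of times. We start from a large $n$ and choose $\kappa$ so small that $R^c\le\lambda$ throughout. Negligible quantities are then $O(\lambda^{-3})$ in $C^3$, also after a dilation by $R$.

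\subsection{A test for trapping}
For a spacelike surface $\X$ with induced metric $\sigma$, put
\begin{equation}\label{A}
\A^\mu=\sigma^{AB}\big(\p_A\p_B\X^\mu+\Gamma^\mu_{\alpha\beta}\,\p_A\X^\alpha\p_B\X^\beta\big).
\end{equation}
The mean curvature vector $\vec H$ is the normal part of $\A$. The expansion along a future null normal $l$ is $-g(\A,l)$. So the surface is trapped exactly when $\vec H$ is past timelike, and this holds if $\A$ is past timelike.

\section{The preliminary estimates}
In Lemma \ref{sig} and Proposition \ref{ren} we fix $L$ and $r_0$, let $m\ls\lambda^{-1}$, and use rest components in a tube $\{|Y|\le L\}$. We do not require $m\lambda=2$ there, so that both results also apply after a dilation.

\subsection{Estimates for the Kerr field}
\begin{lemma}\label{sig}
For all multi-indices $I$,
\begin{equation}\label{symb}
|\p^I\hat h|\ls m\U^{-1-|I|},\qquad |\hat h-m\mathfrak h|+|\p(\hat h-m\mathfrak h)|+|\p^2(\hat h-m\mathfrak h)|\ls m^2 .
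\end{equation}
For $U\le0$, a component of signature $s_2$ satisfies
\begin{equation}\label{peel}
|\p_U^j\p_Y^I\hat h_{\alpha\beta}|\ls m\U^{-1-2s_2-j}.
\end{equation}
\end{lemma}
\begin{proof}
On the support of $\hat h$ we have $r\approx\U$, so \eqref{symb} follows from homogeneity. For bounded $U$ it implies \eqref{peel}. Let $U$ be large and negative. Then $\ell_V\ge\frac12$, and $\ell_A$ equals $X^A/r$ plus a symbol of size $m/r$. Since $X$ is bounded, $|\p_U^j\p_Y^I\ell_A|\ls\U^{-1-j}$. Since $\ell$ is null, $\ell_U=(\ell_1^2+\ell_2^2)/(4\ell_V)$. Hence each component of $\ell$ has size $\U^{-2s_2}$ and gains a factor $\U^{-1}$ under $\p_U$. Signatures add, and \eqref{peel} follows.
\end{proof}

By \eqref{boost}, the laboratory components are bounded by $m\lambda^{-2}\cdot a^{s_2}\U^{-2s_2-1}$ with $a=\lambda^2$. This is the hierarchy of \cite{An,AA}. When $|U|\approx\lambda$, all its levels coincide.

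\begin{lemma}\label{gap}
Let $m\lambda=2$. Then $h_1$ and $m\mathfrak h$ are negligible on $\{u\le-\e/8,\ |u|,|v|,|x|\le50R\}$.
\end{lemma}
\begin{proof}
Dilate by $1/R$. The mass becomes $m/R$, the region lies in a fixed tube, and $|U|\ge\e\lambda/(8R)$ on it. By \eqref{peel} and \eqref{boost}, a component is
\[
O\big(mR^{-1}\lambda^{2s_2-2}(R/\lambda)^{2s_2+1}\big)=O(R^4\lambda^{-4}).
\]
Each laboratory derivative costs at most $O(R)$. The tensor $m\mathfrak h$ is the case $\vec a=0$.
\end{proof}

\subsection{The renormalization}
The components of positive weight are $\hat h_{UU}$ and $\hat h_{UA}$. To remove them, define
\[
\varsigma(U)=\begin{cases}\U^{-1},&U\le0,\\1,&U\ge0,\end{cases}\qquad d(U)=m(\log\lambda+U_+).
\]

\begin{proposition}\label{ren}
Let $-L\lambda\le U_0\le-1$ and $U_1\ge0$, and suppose that $d(U_1)\to0$. For large $\lambda$ there is an embedding $\Theta(U,Y)=(U,Y+\xi(U,Y))$ of $\{U_0\le U\le U_1,\ |Y|\le L\}$, with $\xi=0$ at $U=U_0$, such that $\tilde h=\Theta^*\hat g-\eta$ satisfies
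\begin{gather}
\tilde h_{UU}=\tilde h_{UA}=0,\label{van}\\
|\p_Y^I\xi|+|\p_Y^I\tilde h|\ls d(U),\qquad |\p_U^{j+1}\p_Y^I\xi|+|\p_U^{j+1}\p_Y^I\tilde h|\ls m\varsigma(U),\label{est}\\
|\xi^V|\ls m\log(2+U_+).\label{delay}
\end{gather}
The constants are independent of $U_0$ and $U_1$. The function $\tilde V=V\circ\Theta^{-1}$ is an optical function of $\hat g$.
\end{proposition}
\begin{proof}
Let $p=(p_V,p_1,p_2)$ be dual to $Y$, and let $p^0=(1,0,0)$. For $p$ near $p^0$, the covector $p_U\,dU+p$ is $\hat g$-null for exactly one small value $p_U=-K(U,Y,p)$. We have
\[
K=-\frac{p_1^2+p_2^2}{4p_V}+K',
\]
where $K'$ and its $p$-derivatives obey the first bound in \eqref{symb}. We solve the eikonal equation $\p_U\tilde V+K(U,Y,\p_Y\tilde V)=0$, with $\tilde V=V$ at $U=U_0$, by characteristics. Writing the position as $Y+\xi$ and the momentum as $p^0+q$, these are
\[
\p_U\xi=\p_pK,\qquad \p_Uq=-\p_YK',\qquad \xi=q=0\ \text{ at }U=U_0 .
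\]
We claim that $|\p_Y^Iq|\ls m\varsigma$ and $|\p^I_Y\xi|\ls d$. Suppose that this holds at all orders below $|I|$. The $p$-gradient of $K-K'$ vanishes at $p^0$. Hence, as long as $|\p_Y^I\xi|,|\p_Y^Iq|\le1$,
\[
|\p_U\p_Y^Iq|\ls m\U^{-2},\qquad |\p_U\p_Y^I\xi|\ls|\p_Y^Iq|+m\varsigma .
\]
Now $\int_{U_0}^U\langle U'\rangle^{-2}dU'\ls\varsigma(U)$ and $m\int_{U_0}^U\varsigma\,dU'\ls d(U)$. A continuity argument proves the claim. Differentiating the system in $U$ gives the remaining bounds for $\xi$ in \eqref{est}. In particular $\Theta$ is $C^1$-close to the identity, hence an embedding. The bounds for $\tilde h$ follow from those for $\xi$ and \eqref{symb}.

Since $K$ is homogeneous of degree one in $p$, the function $\tilde V$ is constant on characteristics. These are the null geodesics generating its level sets. So $\p_U\Theta$ is null and orthogonal to $\p_A\Theta$, which is \eqref{van}.

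Finally, the nullity of $\p_U\Theta$ reads $\p_U\xi^V=\hat h_{UU}\circ\Theta+O(m^2\varsigma^2)$. We integrate, using \eqref{peel} for $U\le0$, and \eqref{symb} together with $mU_+\le1$ for $U\ge0$. This gives \eqref{delay}.
\end{proof}

\subsection{The focusing of null planes}
Let $r_0\le1$ and $|X_*|=1$, and define the smooth radial function
\[
\Phi(X)=2\int_\R\big(\mathfrak h_{UU}(U,0,X)-\mathfrak h_{UU}(U,0,X_*)\big)\,dU .
\]
Put $\rho=|X|$. For $\rho\ge r_0$ we have $\mathfrak h_{UU}=(1-Z/r)^2/(2r)$, and $U=-2Z$ on $V=0$. Dropping the part odd in $Z$,
\[
\p_\rho\Phi=2\int_\R\p_\rho\Big(\frac2r-\frac{\rho^2}{r^3}\Big)dZ=-\frac8\rho .
\]
By scaling, $\Phi+8\log r_0$ is a fixed function of $X/r_0$. Hence, with $C$ independent of $r_0$,
\begin{equation}\label{Phi}
\Phi=-8\log\rho\quad\text{for }\rho\ge r_0,\qquad \Phi\ge8\log(1/r_0)-C\quad\text{for }\rho\le r_0 .
\end{equation}

\begin{lemma}\label{focus}
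In Proposition \ref{ren}, let $m\lambda=2$ and $U_0=-\e\lambda/2$, and keep $U_1$ fixed. At points where $v$ is bounded and either $U\ge3r_0$ or $|X|\ge2r_0$, we have, uniformly,
\[
\p_u(\tilde h_{11}+\tilde h_{22})=\Delta\Phi(X)+o(1).
\]
\end{lemma}
\begin{proof}
Let $\vartheta=\frac12\p_U\log\det(\delta_{AB}+\tilde h_{AB})$ be the expansion of the level sets of $\tilde V$. In the Raychaudhuri equation for $\vartheta$, the term due to the non-affine parameter and the quadratic terms are $O(m^2\varsigma^2)$ by \eqref{est}. Also $\vartheta(U_0)=o(m)$.

The Ricci tensor of $\hat g$ is supported in $\{r\le r_0\}$. By \eqref{symb} its $UU$ component is $m\mathcal R+O(m^2)$, where $\mathcal R$ is that of the linearized Ricci tensor of $\mathfrak h$:
\[
2\mathcal R=2\p_U\p_A\mathfrak h_{UA}-\Delta\mathfrak h_{UU}-\p_U^2\mathfrak h_{AA}.
\]
At the points in question, the generator has already crossed the support of $\mathcal R$ or never meets it. Moreover $V$ and $\xi$ are $o(1)$. Therefore
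\[
\vartheta=-m\int_\R\mathcal R(U,0,X)\,dU+o(m)=\frac m4\Delta\Phi+o(m).
\]
The left side of the claim equals $2\lambda\vartheta+o(1)$, and $m\lambda=2$.
\end{proof}

\subsection{Elliptic estimates for the constraint equations}
For data $(\mathbf g,\mathbf k)$ near the Euclidean data $(\mathbf e,0)$, put
\[
w=(\mathsf h,\pi),\qquad \mathsf h=\mathbf g-\mathbf e-\mathbf e\tr_{\mathbf e}(\mathbf g-\mathbf e),\qquad \pi=\mathbf k-\mathbf e\tr_{\mathbf e}\mathbf k,\qquad w'=(\p\mathsf h,\pi).
\]
The constraints take the form $\mathcal C(w):=Pw-N(w)=0$, where
\[
Pw=(\p_i\p_j\mathsf h^{ij},\ \p_i\pi^{ij}),\qquad N(w)=\p_j\big(N^j(\mathsf h)w'\big)+N^0(\mathsf h)(w',w').
\]
Here $N^j,N^0$ are smooth and $N^j(0)=0$.

We use the following result of Mao and Tao \cite[\S2.2]{MT}. For a closed convex circular cone $\mathcal K\subset\R^3$ with nonempty interior, $P$ has a right inverse given by convolution with kernels supported in $\mathcal K$. These kernels are smooth away from $0$, and homogeneous of degree $-1$ for $\mathsf h$ and $-2$ for $\pi$. The operator $P$ is invariant under linear changes of variables. So the same holds for linear images of $\mathcal K$, with bounds polynomial in the norms of the linear map and its inverse.

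Let $|\cdot|_\beta$ be the weighted H\"older norm of exponent $\kappa/4$ for functions decaying like $\langle y\rangle^{-\beta}$, with the H\"older seminorm on $\{|y|\approx\rho\}$ weighted by $\rho^{\beta+\kappa/4}$. Set
\[
\|w\|=|\mathsf h|_{3/4}+|w'|_{7/4},\qquad \|\mathsf F\|_*=\inf\Big\{\sum_j|\mathsf F^j|_{7/4}+|\mathsf F^0|_{11/4}:\ \mathsf F=\p_j\mathsf F^j+\mathsf F^0\Big\}.
\]
Since $1<\frac74<3$ and $2<\frac{11}4<3$, the weighted Schauder estimates show that convolution with such kernels is bounded from $\|\cdot\|_*$ to $\|\cdot\|$. Let $\mathcal V$ be the collection of vector fields $\p_j$ and $y^i\p_j$.

\begin{lemma}\label{glue}
Let $\mathsf S_l$ be finitely many of these right inverses, with cones $\mathcal K_l$. Let $\chi_l$ be functions that are bounded together with all their $\mathcal V$-derivatives. Let $M\ge1$ bound the norm of $\mathsf S=\sum_l\mathsf S_l\chi_l$. Suppose that a closed set $\mathcal Z$ and $w^0\in C^\infty_c$ satisfy
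\[
(\mathcal Z\cap\supp\chi_l)+\mathcal K_l\subset\mathcal Z,\qquad \supp\big(\chi_l\,\mathcal C(w^0)\big)\subset\mathcal Z .
\]
If $M^2\|w^0\|$ is small enough, there is a smooth $w$, supported in $\mathcal Z$, with $\|w\|\ls M\|w^0\|$ and
\[
\mathcal C(w^0+w)=0\quad\text{where }\textstyle\sum_l\chi_l=1 .
\]
All $\mathcal V$-derivatives of $w$ have finite norm. If $w^0$ is negligible, and its support, the kernels and the $\chi_l$ obey bounds polynomial in $R$, then $w$ is negligible.
\end{lemma}
\begin{proof}
We iterate the map $w\mapsto\mathsf S\big(N(w^0+w)-Pw^0\big)$, starting from $0$. If $w$ is supported in $\mathcal Z$, the argument of $\mathsf S$ equals $-\mathcal C(w^0)$ outside $\mathcal Z$. So the map preserves support in $\mathcal Z$. We have $\|Pw^0\|_*\ls\|w^0\|$ and
\[
\|N(w_1)-N(w_2)\|_*\ls(\|w_1\|+\|w_2\|)\|w_1-w_2\|.
\]
Hence the map is a contraction on a ball of radius $CM\|w^0\|$. Applying $P$ to the fixed point equation gives $\mathcal C(w^0+w)=0$ where $\sum\chi_l=1$.

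The commutator of a field in $\mathcal V$ with $\mathsf S_l$ is zero or a convolution with kernels of the same homogeneity. Apply a product $\Gamma^I$ of such fields to the iteration. The only term containing $\Gamma^Iw$ is $\mathsf S\,DN(w^0+w)\Gamma^Iw$, whose norm is at most $\frac12\|\Gamma^Iw\|$ with the same smallness for every $I$. Each other term is bounded by a polynomial without constant term in the norms of derivatives of $w^0$ and of lower derivatives of $w$. Its coefficients are polynomial in the bounds for the kernels and the $\chi_l$. Induction on $|I|$ bounds the iterates and gives the remaining claims.
\end{proof}

\section{Construction of the spacetime}\label{s:st}

\subsection{Energy estimates in the gap}
The gap between the two shocks is the region
\[
\G=\{u<-\e/4,\ \ v<-\e/4,\ \ -2R<t<-\e,\ \ |x|<6R\}.
\]
\begin{proposition}\label{back}
There is a smooth vacuum metric $g$ on $\G$ such that $g-\eta$ is negligible, $g=g_1$ where $u>-\e/2$, and $g=g_2$ where $v>-\e/2$.
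\end{proposition}
\begin{proof}
Let $\chi_1(z)+\chi_2(z)=1$, with $\chi_1=1$ for $z\le-\e/8$ and $\chi_2=1$ for $z\ge\e/8$. Let $\zeta$ be a cutoff equal to $1$ on $\{u,v\le-\e/4,\ |x|\le20R\}$ and supported in $\{u,v<-\e/8,\ |x|<21R\}$. On $[-2R,-\e]\times\R^3$ put
\[
\bar g=\eta+\zeta\,(\chi_1h_1+\chi_2h_2).
\]
By Lemma \ref{gap}, $\bar g-\eta$ is negligible. On $\{\zeta=1\}$, the tensor $\Ric(\bar g)$ is supported in $\{|z|\le\e/8\}$.

\emph{The constraints.} Let $w^0$ be the data of $\bar g$ on $\{t=-\e\}$. We apply Lemma \ref{glue} with one cutoff, equal to $1$ on $\{|z|\le\e/3,\ |x|\le11R\}$ and supported in $\{|z|<\e/2,\ |x|<20R\}$. With $\theta=\e/(400R)$ we take
\[
\mathcal K=\Big\{x^1\ge\sqrt{(x^2)^2+(z/\theta)^2}\Big\},\qquad \mathcal Z=\big\{x^1\ge-20R,\ |z|\le\e/8+\theta(x^1+20R)\big\}.
\]
All bounds are polynomial in $R$, so the correction $w$ is negligible. For $|x|\le20R$ it is supported in $\{|z|<\e/4\}$. We cut it off in $11R\le|x|\le20R$. The resulting data satisfy the constraints on $\{|x|<11R,\ |z|\le3\e/4\}$.

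\emph{The evolution.} Let $W^\mu=g^{\alpha\beta}(\Gamma^\mu_{\alpha\beta}-\bar\Gamma^\mu_{\alpha\beta})$. Let $\chi_3(z)$ equal $1$ for $|z|\le\e/8$ and vanish for $|z|\ge\e/4$. We solve
\begin{equation}\label{red}
\Ric(g)_{\alpha\beta}-\nabla_{(\alpha}W_{\beta)}=(1-\chi_3)\Ric(\bar g)_{\alpha\beta}
\end{equation}
backwards from $t=-\e$. Initially we take the lapse and shift of $\bar g$, and choose their time derivatives so that $W=0$.

Equation \eqref{red} is a quasilinear wave system for $k=g-\bar g$, with source $-\chi_3\Ric(\bar g)$. The data and the source are negligible and are supported in $\{|z|\le\e/4,\ |x|\le21R\}$. Let $E=\|k\|_{L^2}+\|\p k\|_{H^n}$ with $n\ge4$. While $E\le1$, the standard energy estimate gives
\[
\sup E\ls R^c\lambda^{-4}+R^c\big(\lambda^{-4}+\sup E\big)\sup E
\]
on any time interval of length at most $2R$ starting at $t=-\e$. By continuity, $k$ exists down to $t=-2R$ and is negligible. It is smooth by persistence of regularity.

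The data and the source lie in $\{u,v\le-3\e/4\}$, and the speed of propagation is $1+O(\lambda^{-3})$. Hence $k$ and $W$ are supported in $\{u,v\le-\e/2\}$. This gives the statements about $g_1$ and $g_2$.

On $\{\zeta=1\}$ the right side of \eqref{red} vanishes. By the Bianchi identity, $W$ therefore solves a homogeneous wave equation for $|x|\le20R$. By the constraints its Cauchy data vanish for $|x|<11R$. So $W=0$ and $\Ric(g)=0$ on $\G$.
\end{proof}

\subsection{Attaching the black holes}
In the Kerr spacetime $g_1$, let $\M_1$ be the set $\{u>-\e/2,\ t>-2R,\ |x|<6R\}$ with the closure of
\[
J^+\big(\{u=-\e/2,\ v\ge-2\e\}\big)
\]
removed. By \eqref{cones}, no point with $v<-2\e$ is removed. Define $\M_2$ in the same way. We attach each $\M_i$ to $\G$ using the laboratory coordinates, and make no further identifications. The metrics agree on the overlaps. No point in the closure of $\G$ has both $u>-\e/2$ and $v>-\e/2$. So we obtain a Hausdorff vacuum spacetime $(\M,g)$.

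\begin{lemma}\label{past}
Causal curves in $\M$ satisfy $|dy|\le(1+o(1))|dt|$. A past-inextendible causal curve approaches $\{t=-2R\}$ or $\{|x|=6R\}$.
\end{lemma}
\begin{proof}
The first claim follows from \eqref{cones} and Proposition \ref{back}. A past-directed curve in $\M_1$ cannot reach the removed sets. If it reaches $u=-\e/2$, it does so with $v<-2\e$, at a point of $\G$. It cannot leave $\G$ through $u=-\e/4$ or $v=-\e/4$, because near these faces the metric is Kerr and \eqref{cones} applies.
\end{proof}

\subsection{Renormalized charts}\label{s:chart}
We fill in both holes and apply Proposition \ref{ren} to the first, starting the flow at $u=-\e/2$. On the strip $-\e/2\le u\le-\e/4$, for $|v|,|x|\le10R$, the field is negligible. The characteristic system, written in laboratory coordinates, shows that $\xi$ is negligible there as well. We multiply $\xi$ by a function of $u$ that vanishes near $u=-\e/2$ and equals $1$ for $u\ge-\e/3$.

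We do the same for the second hole and extend by the identity across the gap. This gives one map $\Theta$. We write $\tilde g=\eta+\tilde h$ for the pullback of the filled metric. It is described by Proposition \ref{ren} where $u\ge-\e/3$ or $v\ge-\e/3$, and $\tilde h$ is negligible elsewhere. We shall use two such charts, with different filling radii.

\section{The initial data}\label{s:id}
In this section we prove Theorem \ref{t1}. We dilate $\M$ by $1/R$, so that the masses become $\bar m_i=m_i/R$.

\subsection{Construction of the data}
We use the chart of Section \ref{s:chart} with $r_0=1/100$, $L=20$ and $U_1=L\lambda_i$, on the region $\{|t+1|\le\frac12,\ |y|\le5\}$. Here $d(U_1)\ls R^{-1}$. By \eqref{delay}, $\Theta$ moves points by $O(R^{-1}\log\lambda)$. By \eqref{van}, only components of nonpositive weight survive. So \eqref{est} and \eqref{boost} give, in laboratory components,
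\begin{equation}\label{far}
|\tilde h|+|\p\tilde h|\ls R^{-1},\qquad |\p^2\tilde h|\ls\lambda R^{-1}.
\end{equation}
In particular, $t$ is a time function for $\tilde g$.

Let $w^0$ be the data induced by $\tilde g$ on $\{t=-1\}$, cut off in $4\le|y|\le5$. Interpolating in \eqref{far} gives $\|w^0\|\ls R^{-1}\lambda^{\kappa/4}=R^{-3/4}$. On $\{|y|\le4\}$ the constraints hold outside the filled regions. These lie in the balls $\mathcal B_1,\mathcal B_2$ of radius $\frac1{10}$ centred at $x=0$, $z=\mp1$.

We apply Lemma \ref{glue} with $\mathcal Z=\{|y|\ge4\}$ and with finitely many cones of half-angle $\pi/8$. We take $\chi_l$ supported in $\mathcal K_l\cap\{|y|\ge3\}$, with $\sum\chi_l=1$ for $|y|\ge\frac72$. The hypothesis on $\mathcal Z$ holds because $|y+y'|\ge|y|$ for $y,y'\in\mathcal K_l$. We obtain smooth data $w^0+w$ on $\R^3$ of norm $O(R^{-3/4})$. They are unchanged on $\{|y|\le4\}$ and satisfy the constraints outside the filled regions. They are asymptotically flat of order $3/4$, with all derivatives.

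Now we restore the holes. By \eqref{cones}, the hypersurface
\[
\Sigma_0=\Theta(\{t=-1,\ |y|<4\})\cap\M
\]
is spacelike and acausal for $g$. Near each hole it is a graph of $V$ over $(U,X)$ with small gradient. So it projects diffeomorphically to the $(X,Z)$-space, and the part $B_i$ removed in Section \ref{s:kerr} is a ball. On $\{|y|<4\}\setminus(B_1\cup B_2)$ we take the data induced by $g$ on $\Sigma_0$, and elsewhere we take $w^0+w$. This defines vacuum data $(\Sigma,\mathbf g,\mathbf k)$, and
\begin{equation}\label{small}
|\mathbf g-\mathbf e|+\langle y\rangle\big(|\p\mathbf g|+|\mathbf k|\big)\ls R^{-3/4}\quad\text{outside }\mathcal B_1\cup\mathcal B_2 .
\end{equation}
A curve joining the horizons crosses the slab $\{|z|\le\frac12\}$. This proves (i).

\subsection{The ADM energy}
We first show that, in laboratory components on $\{t=-1,\ |y|\le4\}$,
\begin{equation}\label{lin}
\tilde h=\sum_{i=1,2}\big(\bar m_i\mathfrak h_i+\mathcal L_{\xi_i}\eta\big)+O(R^{-2}\log\lambda).
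\end{equation}
By Lemma \ref{gap} it suffices to consider one hole, in the region where $\xi$ has not been cut off. Since $\xi^U=0$,
\[
\tilde h_{\alpha\beta}=(\mathcal L_\xi\eta)_{\alpha\beta}+\p_\alpha\xi^A\p_\beta\xi^A+(\Theta^*\hat h)_{\alpha\beta}.
\]
The laboratory derivatives of $\xi^A$ are $O(R^{-1})$. We estimate $\Theta^*\hat h-\bar m\mathfrak h$ in rest components.
\begin{itemize}
\item The term $\hat h-\bar m\mathfrak h$ is $O(\bar m^2)$.
\item The displacement $\hat h\circ\Theta-\hat h$ is $O(\bar m\U^{-2}d(U))=O(\bar m^2\log\lambda)$.
\item The terms containing $\p\xi$ are $O(\bar m^2)$ in the $UU$ component and $O(\bar mR^{-1})$ in the others.
\end{itemize}
Since $\lambda\bar m\approx R^{-1}$, \eqref{boost} gives \eqref{lin}.

Let $\psi$ be radial, equal to $0$ for $|y|\le2$ and to $1$ for $|y|\ge3$. Integration by parts gives
\[
16\pi E_{ADM}=\int\psi\,\p_i\p_j\mathsf h^{ij}\,dy+I(\mathsf h),\qquad I(\mathsf h)=-\int\mathsf h^{ij}\p_i\p_j\psi\,dy .
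\]
By the constraints, the first integral is $O(\|w^0+w\|^2)=O(R^{-3/2})$. We evaluate $I$ on the terms of \eqref{lin}. For a tensor that is smooth on $\{|y|\le3\}$ we have $I=\int(1-\psi)\p_i\p_j\mathsf h^{ij}$, and $\p_i\p_j\mathsf h^{ij}$ is twice the $tt$ component of its linearized Einstein tensor. This vanishes for $\mathcal L_\xi\eta$.

The linearized Einstein tensor of $\bar m_i\mathfrak h_i$ is $8\pi$ times a conserved symmetric tensor supported in $\{r\le r_0\}$. In the rest frame this tensor has energy $\bar m_i$, the mass of the Schwarzschild exterior, and zero momentum, by spherical symmetry. Its laboratory energy is therefore $\gamma_i\bar m_i$. Hence $E_{ADM}=\gamma_1\bar m_1+\gamma_2\bar m_2+O(R^{-3/2})$. Undoing the dilation proves (ii).

\subsection{Absence of a common trapped surface}
Let $\Omega\subset\R^3$ be a compact domain whose boundary lies in $\Sigma$ and is weakly outer trapped. Thus $\mathbf H+\tr_{\p\Omega}\mathbf k\le0$, where $\mathbf H$ is the mean curvature for the outer normal $\nu$. We show that $\Omega$ does not meet $\{z=0\}$, which proves (iii).

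Let $\phi$ be a fixed quadratic form whose Euclidean Hessian has trace at least $c>0$ on every plane. We claim that $\phi|_\Omega$ has no local maximum outside $\mathcal B_1\cup\mathcal B_2$. It has none in the interior of $\Omega$, since it is strictly subharmonic. At a maximum on $\p\Omega$ we would have $0\le\p_\nu\phi\ls\langle y\rangle$. Then \eqref{small} gives
\[
0\ge\Delta_{\p\Omega}\phi=\tr_{\p\Omega}\nabla^2\phi-\mathbf H\,\p_\nu\phi\ge c-O(R^{-3/4}),
\]
a contradiction.

Take first $\phi=|x|^2+z^2/100$. Its maximum over $\Omega$ is attained in $\mathcal B_1\cup\mathcal B_2$, so $|x|^2<1/40$ on $\Omega$. Next take $\phi=|x|^2-z^2/2$, which is then negative on $\Omega\cap\{|z|=\frac12\}$. If $\Omega$ met $\{z=0\}$, the maximum of $\phi$ over $\Omega\cap\{|z|\le\frac12\}$ would be nonnegative. It would thus be attained where $|z|<\frac12$, contrary to the claim. This completes the proof of Theorem \ref{t1}.\qed

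\section{The formation of trapped surfaces}
In this section we prove Theorem \ref{t2}. We return to the undilated units. The constants are chosen in the order $r_0$, $c_0$, $\e$, $\lambda$. Constants in $O(\cdot)$ are independent of $\e$, provided that $\lambda$ is large in terms of $\e$.

\subsection{The two caps}
Choose $r_0\le1$ so small that the closed discs $D_i$ of radius $2r_0$ about $x_i$ lie in $D$, and that
\[
\Psi_i^0=G_i+8\log|x-x_i|+\Phi(x-x_i)
\]
is positive in $D$. This is possible by \eqref{Phi}. The function $\Psi^0_i$ is smooth, equals $G_i$ outside $D_i$, and satisfies $\Delta\Psi_i^0=\Delta\Phi(x-x_i)$.

Let $\tau$ solve $\Delta\tau=-1$ in $D$ with $\tau=0$ on $\p D$, and let $\p_n$ be the inward normal derivative. By \eqref{adm} and the Hopf lemma, for a small $c_0>0$ the functions $\Psi_i=\Psi_i^0-c_0\tau+3\e$ satisfy
\begin{equation}\label{Psi}
\Psi_i>3\e\ \text{ in }D,\qquad \p_n\Psi_i>0\ \text{ and }\ \p_n\Psi_1\,\p_n\Psi_2>4\ \text{ on }\p D .
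\end{equation}

Let $\tau_1$ be the minimum of $\tau$ on $D_1\cup D_2$. Fix a smooth concave nondecreasing function $F$ with $F(0)=-3$ and $F=0$ on $[\tau_1,\infty)$. Put
\[
f_i=\e F(\tau)+\frac{3r_0\,\tau}{\tau_1\lambda_i}.
\]
Then $\lambda_if_i\ge3r_0$ on $D_i$, and $\lambda_if_i<U_1$ on $D$ for a fixed constant $U_1$. The function $\varphi=-\Delta f_1$ is the sum of the nonnegative terms $\e F'(\tau)$, $-\e F''(\tau)|\nabla\tau|^2$ and $3r_0/(\tau_1\lambda)$. Therefore
\begin{equation}\label{f}
\lambda^{-1}\ls\varphi\ls\e,\qquad |\nabla f_1|+|\nabla^2f_1|\ls\varphi .
\end{equation}

We use the chart of Section \ref{s:chart} with this $r_0$ and $U_1$ and a large fixed $L$. Its domain is
\[
\{|x|<L,\ t>-R\}\cap\Big(\{u<U_1/\lambda_1,\ v<-2\e\}\cup\{v<U_1/\lambda_2,\ u<-2\e\}\Big).
\]
In this chart we define two caps, as graphs over $\overline D$:
\[
S_1:\ (u,v)=(f_1,-\Psi_1),\qquad S_2:\ (u,v)=(-\Psi_2,f_2).
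\]
They meet along the curve $\{u=v=-3\e,\ x\in\p D\}$.

On $S_1$ we have $U\ge3r_0$ or $|X|\ge2r_0$, while $V$ and the rest components of $\xi$ are $o(1)$. So $\Theta(S_1)$ lies in $\{r>r_0\}$, where the filled metric is the true one.

We also have $\Theta(S_1)\subset\M$. This is clear where $u\le-\e/2$. By \eqref{delay}, the laboratory coordinates are bounded on $\Theta(S_1)$, and we take $L$ much larger than this bound. A causal curve from $\{u=-\e/2,\ v\ge-2\e\}$ to a point near $\Theta(S_1)$ then stays where the optical function $\tilde v=\lambda\tilde V$ of Proposition \ref{ren} is defined. By \eqref{cones}, $\tilde v\ge-2\e$ along it. But $\tilde v\le-3\e+o(1)$ on $\Theta(S_1)$, so there is no such curve.

\begin{proposition}\label{caps}
For small $\e$ and large $\lambda$, both caps are spacelike and have past timelike mean curvature vector.
\end{proposition}
\begin{proof}
We treat $S_1$. Put $\delta=\lambda^{-1}\log\lambda$. By \eqref{van}, \eqref{est} and \eqref{boost},
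\[
\tilde h=O(\delta),\qquad \tilde h_{vv},\ \tilde h_{vA}=O(\delta^2),\qquad\text{hence}\qquad \tilde g^{uu},\ \tilde g^{uA}=O(\delta^2).
\]
A first derivative of $\tilde h$ of positive weight is either negligible or a $\p_u$-derivative of a component of weight zero. So the Christoffel symbols with lowered indices obey
\begin{equation}\label{chr}
\Gamma_{\mu\alpha\beta}=\begin{cases}O(1),&\omega\ge1,\\O(\delta),&\omega=0,\\O(\delta^2),&\omega\le-1.\end{cases}
\end{equation}
Moreover $\Gamma_{uAB}=-\frac12\p_u\tilde h_{AB}$ up to a negligible error.

The tangent vectors are $\p_A\X=\p_A+\p_Af_1\,\p_u-\p_A\Psi_1\,\p_v$. By \eqref{f} the induced metric is $\sigma_{AB}=\delta_{AB}+O(\e)$. Put $Q_\mu=\sigma^{AB}\Gamma_{\mu\alpha\beta}\p_A\X^\alpha\p_B\X^\beta$. Each index $\alpha$ or $\beta$ equal to $u$ comes with a factor $O(\varphi)$. Counting weights in \eqref{chr} and using Lemma \ref{focus}, we find
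\[
Q_u=-\tfrac12\Delta\Phi+O(\e),\qquad Q_A=O(\varphi+\delta),\qquad Q_v=O(\varphi^2+\varphi\delta+\delta^2).
\]
(Where $u\le-\e/3$, the first formula holds because $\tilde h$ is negligible and $\Delta\Phi=0$.) Note that $\delta^2=o(\varphi)$ by \eqref{f}. Raising the index and inserting into \eqref{A} gives
\[
\A^u=-\varphi\,(1+O(\e)),\qquad \A^v=-\Delta\Psi_1+\Delta\Phi+O(\e)=-c_0+O(\e),\qquad \A^A=O(\varphi+\delta).
\]
Consequently
\[
\tilde g(\A,\A)=-\varphi\,(c_0+O(\e))+O(\varphi^2+\delta^2)<0 .
\]
Since $\A^u+\A^v<0$, the vector $\A$ is past timelike.
\end{proof}

\subsection{Rounding the corner}
Near the common boundary of the caps, $\tilde h$ is negligible and $f_i\to f:=\e F(\tau)$ smoothly. We first work with $\tilde g=\eta$ and $f_i=f$. Since $F'(0)>0$, the proof of Proposition \ref{caps} applies near $\p D$ in this case too.

Let $\theta$ denote a point of $\p D$, parametrized by arclength. Let $\X^-(s,\theta)$ be the point of $S_1$ over $\theta-sn$, for $s\le0$. Let $\X^+(s,\theta)$ be the point of $S_2$ over $\theta+sn$, for $s\ge0$. Extend both smoothly across $s=0$, and write $\X^+-\X^-=sJ(s,\theta)$. At $s=0$,
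\[
\p_s\X^-=-n-\p_nf\,\p_u+\p_n\Psi_1\,\p_v,\qquad \p_s\X^+=n-\p_n\Psi_2\,\p_u+\p_nf\,\p_v .
\]
Therefore
\[
J(0,\theta)=2n-(\p_n\Psi_2-\p_nf)\,\p_u-(\p_n\Psi_1-\p_nf)\,\p_v .
\]
Its squared length is $4-\p_n\Psi_1\p_n\Psi_2+O(\e)$. By \eqref{Psi}, $J$ is past timelike near $s=0$.

Every convex combination of $\p_s\X^-$ and $\p_s\X^+$ at $s=0$ has a negative $u$ component and a positive $v$ component. It is therefore spacelike. It is also orthogonal to the unit vector $\p_\theta\X^\pm$.

Fix a smooth $\psi$ with $\psi(s)=0$ for $s\le-1$, $\psi(s)=s$ for $s\ge1$, and $\psi''>0$ on $(-1,1)$. For small $\varrho\le\e$ put
\[
\X=\X^-+\varrho\,\psi(s/\varrho)\,J .
\]
This agrees with $\X^\pm$ for $\pm s\ge\varrho$. For $|s|\le\varrho$ let $\mathsf a=\psi'(s/\varrho)\in[0,1]$. Then $\p_s\X=(1-\mathsf a)\p_s\X^-+\mathsf a\,\p_s\X^++O(\varrho)$, so $\X$ is spacelike. Apart from the term $\varrho^{-1}\psi''J$ in $\p_s^2\X$, the first and second derivatives of $\X$ are continuous functions of $(\mathsf a,\theta)$, up to $O(\varrho)$. Hence
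\[
\vec H=\varrho^{-1}\psi''(s/\varrho)\,\sigma^{ss}J^\perp+\vec H_{\mathsf a}(\theta)+O(\varrho).
\]
Here $\vec H_{\mathsf a}$ is continuous, and $\vec H_0,\vec H_1$ are the mean curvature vectors of the caps at $s=0$. The normal part $J^\perp$ is uniformly past timelike.

If $\mathsf a$ is close to $0$ or $1$, then $\vec H_{\mathsf a}+O(\varrho)$ is past timelike, and so is the sum. For the other values of $\mathsf a$, the factor $\psi''$ is bounded below and the first term dominates. So $\vec H$ is past timelike once $\varrho$ is small.

We fix such a $\varrho$, small enough also for the next subsection, and use the same formula for finite $\lambda$. By continuity, the rounded part remains trapped for large $\lambda$. We obtain a smooth trapped sphere $S$ in the chart, of area $2|D|+O(\e)$. As $\lambda\to\infty$ it converges smoothly to a sphere $S_\infty$, built in the same way from $f$.

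\subsection{Position of the surface}
\emph{The sphere is acausal.} We first check that all chords of $S_\infty$ are $\eta$-spacelike. Consider the surface before rounding, and let $[\,\cdot\,]$ denote differences between two points. On one cap we have $|[u][v]|\ls\e|[x]|^2$. For a point of $S_1$ over $x$ and a point of $S_2$ over $x'$,
\[
[u]=f(x)+\Psi_2(x')\ge0,\qquad [v]=-\Psi_1(x)-f(x')\le0 .
\]
Both inequalities are strict unless $x,x'\in\p D$. In each case the chord is spacelike.

After rounding, take two points in a sufficiently small neighbourhood, independent of $\varrho$, of a point of the corner. Their chord is $[s]\,\mathsf v+[\theta]\,\p_\theta\X$ up to a small multiple of $|[s]|+|[\theta]|$, where $\mathsf v$ is one of the convex combinations above. So it is spacelike. The remaining chords affected by the rounding join points a definite distance apart. They stay spacelike for small $\varrho$, by compactness.

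Since $S_\infty$ is compact and spacelike, its chords are uniformly spacelike. The same then holds for $S$, which in particular is embedded. A causal curve joining two points of $\Theta(S)$ has bounded laboratory coordinates. Followed to the past, it stays in the chart, because $u$ and $\tilde v$ do not increase in $\M_1$, their mirror images do not increase in $\M_2$, and the metric in the gap is almost flat. By \eqref{cones} it is causal for $\tilde g=\eta+O(\delta)$. This is incompatible with uniformly spacelike chords.

\emph{The sphere lies in the development.} By Lemma \ref{past}, every past-inextendible causal curve starting near $\Theta(S)$ passes from $t=-3R/4$ to $t=-5R/4$ within $\{|y|\le2R\}$. So it crosses $\Sigma_0$. Thus $\Theta(S)$ lies in the interior of the domain of dependence of $\Sigma_0$. By the theorem of Choquet-Bruhat and Geroch \cite{CBG}, this set embeds isometrically in the maximal development of $\Sigma$. The image contains all causal curves between its points, so the sphere is acausal there as well.

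\emph{The sphere encloses both holes.} Let $\Pi_1=\{X=0,\ Z<0\}\cap\M_1$ be the surface swept out by the axis behind the first hole. On it $u>-4R/\lambda^2$, and the line $X=Z=0$ has been removed. So $\Pi_1$ is a closed submanifold of $\M$ without boundary. It meets $\Sigma_0$ in an arc running from $\p B_1$ to the outer boundary of $\Sigma_0$.

The sphere can meet $\Pi_1$ only on $S_1$, over points $x=x_1+O(\delta)$. Near $x_1$ the function $U=\lambda f_1$ is at least $3r_0$ and has bounded gradient. By \eqref{est}, the map from $x$ to the coordinate $X$ on $\Theta(S_1)$ is $C^1$-close to $x-x_1$ there. Hence $\Theta(S)$ meets $\Pi_1$ exactly once, and transversally.

Projection to $\Sigma_0$ along a timelike vector field is a homotopy in $\M$, and preserves the intersection number modulo $2$. So the projected sphere, which lies in $\{|y|\le2R\}$, separates $B_1$ from infinity. The same holds for $B_2$. This completes the proof of Theorem \ref{t2}.\qed

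\section{A Scaling Argument}
It remains to prove Theorem \ref{t3}. We first need admissible domains.

For $b=0$, take $x_1=x_2=0$ and let $D$ be the disc of radius $\rho_0<4$. Then $G_i=8\log(\rho_0/|x|)$, so $|\nabla G_i|=8/\rho_0>2$ on $\p D$. Thus $D$ is admissible, and $2|D|\to32\pi$ as $\rho_0\to4$.

For $b>0$ we use the explicit solution of Eardley and Giddings \cite[Section III]{EG}. For $0<\mathsf c<1$, the conformal map
\[
\zeta\longmapsto\frac{2(1-\mathsf c^2)}{\mathsf c}\log\frac{1+\mathsf c\zeta}{1-\mathsf c\zeta}
\]
takes the unit disc to a domain on whose boundary $|\nabla G_1||\nabla G_2|=4$, where $x_1,x_2$ are the images of $\pm\mathsf c$. The distance between these points is
\[
b(\mathsf c)=\frac{4(1-\mathsf c^2)}{\mathsf c}\log\frac{1+\mathsf c^2}{1-\mathsf c^2},
\]
and its maximum is approximately $3.219$. Given $0<b\le3.2$, choose $\mathsf c$ with $b(\mathsf c)>b$ and shrink the configuration by the factor $b/b(\mathsf c)$. Both gradients increase, so the new domain is admissible and $|x_1-x_2|=b$.

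Now fix Kerr parameters $(m_i,\vec a_i)$. For large $\mathcal E$ we apply Theorems \ref{t1} and \ref{t2} to the parameters $(m_i/\mathcal E,\vec a_i/\mathcal E)$, so that $\lambda_i=2\mathcal E/m_i$. We then replace $g$ by $\mathcal E^2g$. This preserves the vacuum equations, causality and the signs of the expansions. It multiplies masses, energies and lengths by $\mathcal E$, and areas by $\mathcal E^2$. The holes now have the prescribed parameters and the energies $\gamma_im_i=\mathcal E+m_i^2/(4\mathcal E)$. The impact parameter is $b\,\mathcal E$, and the initial distance is at least $\frac12(2\mathcal E/m_1)^\kappa\mathcal E$. Theorem \ref{t3} follows.\qed

\end{document}
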